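\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\e{\varepsilon}
\def\sH{\mathsf H}
\def\sE{\mathsf E}

\begin{document}

\title[Palais-Smale sequences for Liouville equations]{The Palais-Smale condition and the $C^0$-convergence for Liouville equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we describe all Palais-Smale sequences of the Liouville functional with positive curvature data on a compact surface, closed or with exponential Neumann boundary condition, and of the $Q$-curvature functional in every even dimension. The quantization of Li-Shafrir \cite{LS} and the boundary $C^0$-convergence of Bi-Li-Liu-Peng \cite{BLLP} concern exact solutions. We prove that a non-compact Palais-Smale sequence is a weighted sum of standard bubbles, up to an error which tends to zero in the energy norm, and also in $C^0$ once the gradient of the functional is subtracted. No bound on the energy or on the Morse index is assumed. It follows that the Palais-Smale condition holds if and only if the total mass is not a sum of masses of bubbles. By a different method, we also prove the Palais-Smale condition for the singular Toda system of every simple Lie algebra, away from an explicit locally finite family of hyperplanes.
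\end{abstract}
\maketitle

\section{Introduction}

A min-max argument produces a sequence of approximate solutions, and one has to understand how such a sequence can fail to converge. For equations with the critical Sobolev exponent, the answer is Struwe's global compactness theorem \cite{St}. For harmonic maps from surfaces, the corresponding statement is false, because a Palais-Smale sequence may lose energy in the necks \cite{Pa}. For Liouville type equations the question has, to our knowledge, remained open.

Sequences of exact solutions are well understood. For $-\Delta u_k=K_ke^{u_k}$ with bounded mass, Brezis-Merle \cite{BM} showed that blow-up takes place at finitely many points. Li-Shafrir \cite{LS} showed that each point carries a mass in $8\pi\N$ when $K_k\geq0$ converges uniformly. Under stronger assumptions, Li \cite{Li} proved that $u_k$ differs from one bubble by a bounded function, and Chen-Lin \cite{CLin}, Zhang \cite{Zh} and Gluck \cite{Gl} refined this to a $C^0$-convergence. At a boundary with the condition $\partial_\nu u=e^{u/2}$, the corresponding three steps are due to Guo-Liu \cite{GL}, Bao-Wang-Zhou \cite{BWZ} and Bi-Li-Liu-Peng \cite{BLLP}; see also \cite{JLMR} for the disk. For the $Q$-curvature equation, quantization was proved in \cite{DR,Ma,Nd,Mar2}.

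Much less is known about approximate solutions. The model case is the mean field functional on a closed surface,
\begin{equation}\label{eq:MF}
J_\rho(u)=\frac12\int_M|\nabla u|^2dV+\rho\,\bar u-\rho\log\int_MKe^udV,\qquad K>0,
\end{equation}
where $\bar u$ is the mean value of $u$. It is coercive modulo constants for $\rho<8\pi$. Whether it satisfies the Palais-Smale condition for $\rho>8\pi$, $\rho\notin8\pi\N$, is a problem going back to the works of Struwe-Tarantello \cite{ST} and Ding-Jost-Li-Wang \cite{DJLW}. The variational existence theory for \eqref{eq:MF}, for constant $Q$-curvature and for Toda systems \cite{Dj,DM,Nd,BJMR} avoids the problem by means of Struwe's monotonicity trick or Lucia's deformation lemma \cite{Lu}, which replace approximate solutions by exact solutions of nearby equations. Ohtsuka-Suzuki \cite{OS} proved concentration at finitely many points for non-compact Palais-Smale sequences, with a lower bound for the masses. The closest result we know is that of Malizia \cite{Mz}, who obtained compactness on closed surfaces under an additional bound on the Morse index.

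The difficulty is the following. An error which is small in $H^{-1}$ amounts to replacing $K$ by $Ke^{e_k}$ with $e_k\to0$ in $H^1$. These potentials are bounded neither from above nor away from zero, so the $\sup+\inf$ inequality and the pointwise estimates in the necks are lost.

\medskip

In this paper, we solve this problem, with or without boundary. We first fix the notation. Let $(M,g)$ be a smooth compact connected Riemannian manifold of even dimension $n$, with distance $d$, and let $\N=\{1,2,\dots\}$. We treat two cases together.
\begin{itemize}
\item[(A)] $M$ is closed. $P$ is a formally self-adjoint differential operator with smooth real coefficients and principal part $(-\Delta)^{n/2}$, whose kernel consists of the constants. $K$ is continuous and positive.
\item[(B)] $n=2$, $\partial M\neq\emptyset$ and $P=-\Delta$. The functions $K\in C^0(M)$, $h\in C^0(\partial M)$ satisfy either $K>0$, $h\geq0$, or $K\equiv0$, $h>0$.
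\end{itemize}
All boundary terms below are absent in case (A). Given bounded functions $\varphi,\psi$, we consider
\begin{equation}\label{eq:main}
\begin{cases}
Pu+\varphi=Ke^u&\text{in }M,\\
\partial_\nu u+\psi=he^{u/2}&\text{on }\partial M,
\end{cases}
\end{equation}
where $\nu$ is the outer normal. Define the measures
$$\mu[u]=Ke^udV+he^{u/2}ds,\qquad\omega=\varphi\,dV+\psi\,ds,$$
and assume $\rho:=\omega(M)>0$. The functional of \eqref{eq:main} on $X=H^{n/2}(M)$ is
$$I(u)=\frac12\langle Pu,u\rangle+\int_Mu\,d\omega-\int_MKe^udV-2\int_{\partial M}he^{u/2}ds,$$
where $\langle Pu,v\rangle=\int_M\nabla u\cdot\nabla v\,dV$ in case (B). Thus $I'(u)=Pu+\omega-\mu[u]\in X^*$. For $T\in X^*$, let $GT\in X$ be the solution with mean zero of $Pv=T-T(1)/|M|$. In case (B), a conformal change of $g$ preserves the form of $I$, and we always choose $g$ so that a collar of $\partial M$ is a union of flat cylinders.

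Put $\Lambda=n!\,|S^n|$, so that $\Lambda=8\pi$ for $n=2$. The standard bubble $\beta_{a,\lambda}$ with center $a$ and scale $\lambda$ is the following probability measure on $M$. If $a\notin\partial M$, it is proportional to
$$D_{a,\lambda}^{-n}\,dV,\qquad D_{a,\lambda}(x)=\lambda^2+d(x,a)^2 .$$
If $a\in\partial M$, it is proportional to $8K(a)\lambda^2D_{a,\lambda}^{-2}\,dV+\sqrt8\,h(a)\lambda D_{a,\lambda}^{-1}\,ds$, where now
$$D_{a,\lambda}(x)=\big(K(a)+\tfrac12h(a)^2\big)\lambda^2+\sqrt2\,h(a)\lambda\,d(x,\partial M)+d(x,a)^2 .$$

The first result is a global compactness theorem.

\begin{thm}\label{thm:1}
Assume (A) or (B). Let $u_k\in X$ satisfy $I'(u_k)\to0$ in $X^*$, and put $e_k=GI'(u_k)$, so that $e_k\to0$ in $X$. After passing to a subsequence, either $u_k$ converges in $X$, or there are $l\geq1$, points $a_k^i\in M$, scales $\lambda_k^i\to0$ and weights $m_k^i>0$, $1\leq i\leq l$, with the following properties. We write $\beta_k^i=\beta_{a_k^i,\lambda_k^i}$.
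\begin{itemize}
\item[(1)] For $i\neq j$, we have $d(a_k^i,a_k^j)/(\lambda_k^i+\lambda_k^j)\to\infty$.

\item[(2)] For each $i$, either $a_k^i\in\partial M$ and $m_k^i\to4\pi$, or $d(a_k^i,\partial M)/\lambda_k^i\to\infty$ and $m_k^i\to\Lambda$. In case (A), always $m_k^i\to\Lambda$.

\item[(3)] Quantization: $\mu[u_k]-\sum_im_k^i\beta_k^i\to0$ in total variation. In particular $\rho=\sum_i\lim_km_k^i$.

\item[(4)] Convergence in $C^0$ and in the energy norm: the remainder
$$\mathcal R_k=u_k-\bar u_k+G\omega-\sum_{i=1}^lm_k^i\,G\beta_k^i$$
satisfies $\|\mathcal R_k-e_k\|_{C^0(M)}\to0$ and $\|\mathcal R_k\|_X\to0$.
\end{itemize}
\end{thm}

Recall that $I$ satisfies $(PS)_c$ if every sequence with $I'(u_k)\to0$ and $I(u_k)\to c$ has a convergent subsequence. The Palais-Smale condition means $(PS)_c$ for all $c\in\R$. Let $m_*=\Lambda$ in case (A) and $m_*=4\pi$ in case (B).

\begin{thm}\label{thm:2}
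Assume (A) or (B). Then $I$ satisfies the Palais-Smale condition if and only if $\rho\notin m_*\N$. More precisely:
\begin{itemize}
\item[(1)] If $\rho\notin m_*\N$, every sequence with $I'(u_k)\to0$ has a convergent subsequence. In particular, $\|I'\|_{X^*}$ is bounded away from zero outside some ball of $X$.

\item[(2)] If $\rho=m_*$, then $(PS)_c$ fails for some $c\in\R$. If $\rho=lm_*$ with an integer $l\geq2$, then $(PS)_c$ fails for every $c\in\R$.
\end{itemize}
\end{thm}

In case (A), the functional $J(u)=\frac12\langle Pu,u\rangle+\int u\,d\omega-\rho\log\int Ke^u$ is invariant under the addition of constants. When $\int Ke^u=\rho$, we have $J'(u)=I'(u)$ and $J(u)=I(u)+\rho-\rho\log\rho$, and the sequences constructed for (2) are normalized in this way. So Theorem \ref{thm:2} also holds for $J$ on $X/\R$. In particular, \emph{the functional \eqref{eq:MF} satisfies the Palais-Smale condition exactly when $\rho\notin8\pi\N$.} Taking for $P$ the Paneitz operator or the critical GJMS operator, and $\varphi=nQ_g$, we get the same answer for the $Q$-curvature functionals of Djadli-Malchiodi \cite{DM} and Ndiaye \cite{Nd}. The operator $P$ is allowed to have negative eigenvalues.

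Part (2) shows a difference from Struwe's theorem: the mass of a Palais-Smale sequence is quantized, but its energy is not. The sign conditions on $K$ and $h$ are essential to our proof. We do not treat the case $K<0$ of \cite{LMR}, where the mass may be unbounded.

\medskip

Our last result concerns systems and singular sources. Let $M$ be a closed surface with Green's function $G(x,y)$. Let $A=(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra of rank $q$, and choose $d_i>0$ so that $(d_ia_{ij})$ is symmetric and positive definite. Let $S\subset M$ be finite, let $\alpha_p\in(-1,\infty)^q$ for $p\in S$, and put
$$h_j=h_j^*\exp\Big(-4\pi\sum_{p\in S}\alpha_{p,j}G(\cdot,p)\Big),$$
where $h_j^*$ is smooth and positive. For $\rho_1,\dots,\rho_q>0$ and $v\in H^1(M,\R^q)$ with mean zero, set
$$\mathcal J(v)=\frac12\sum_{i,j}d_ia_{ij}\int_M\nabla v_i\cdot\nabla v_j\,dV-\sum_jd_j\rho_j\log\int_Mh_je^{(Av)_j}dV .$$
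Then $v$ is a critical point if and only if $u=Av$ solves the Toda system
$$-\Delta u_i=\sum_ja_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}dV}-\frac1{|M|}\Big).$$
For the compactness of exact solutions, see \cite{JLW,LYZ}. The Weyl group $W$ is the finite group generated by the maps of $\R^q$ which replace one coordinate $\xi_i$ by $\xi_i-(A\xi)_i$. With $\gamma_p=A^{-1}\alpha_p$, define the locally finite sets
$$\Sigma_j=\Big\{4\pi m+4\pi\sum_{p\in S}(\gamma_p-w_p\gamma_p)_j\ :\ m\in\Z,\ w_p\in W\Big\}.$$

\begin{thm}\label{thm:3}
Suppose $\rho_j\notin\Sigma_j$ for all $j$. Then every sequence with $\mathcal J'(v^k)\to0$ and $\sup_k\mathcal J(v^k)<\infty$ has a subsequence which converges in $H^1$.
\end{thm}

If $S=\emptyset$, or if all $\alpha_{p,j}$ are integers, the assumption is just $\rho_j\notin4\pi\N$. The case $q=1$ is the singular mean field equation. There we exclude the critical set of Bartolucci-Tarantello \cite{BT} and at most finitely many further values.

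\medskip

Let us explain the proofs. For Theorem \ref{thm:1}, we absorb the error into the potential, as in \cite{OS}, and use only that it has small mean oscillation on all small balls. We replace the value of $u_k+n\log r$ by a height $H_k(x,r)$ attached to the ball $B_r(x)$. The height controls the density of $\mu[u_k]$ in $L^2$ on every ball of small mass. When $r$ doubles, the error changes the height very little, while a bubble inside the ball lowers it by a definite amount. Hence the mass decays geometrically away from the nearest bubble, whatever the positions of the other bubbles; see Lemma \ref{lem:decay}. This decay is summable against the logarithm, which gives the $C^0$-convergence. The selection of bubbles is of the type used in \cite{LS,DR}, and estimates in integral form were used for exact solutions by Malchiodi \cite{Ma}.

For Theorem \ref{thm:3}, we use the flat connection of the Toda system and its holonomy, which appear in the classification theorem of Jost-Wang \cite{JW}. Along a Palais-Smale sequence the connection is not flat. However, its curvature is small in $L^1$ on small disks, and this is enough to quantize the masses.

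\medskip

Sect. \ref{sec:basic} contains the estimates for the height and the selection of bubbles. In Sect. \ref{sec:1}, we prove the decay estimate and Theorem \ref{thm:1}. Theorems \ref{thm:2} and \ref{thm:3} are proved in Sect. \ref{sec:2} and Sect. \ref{sec:3}.

\section{Some basic lemmas}\label{sec:basic}

In this section, we rewrite the problem in integral form, introduce the height and find the bubbles.

In case (A), let $N=M$, $\Gamma=\emptyset$, and $\hat\sigma=\sigma$ for a measure $\sigma$ on $M$. In case (B), let $N$ be the double of $M$ and $\Gamma=\partial M\subset N$. By the choice of $g$, this is a smooth closed Riemannian surface. We extend functions evenly to $N$, and let $\hat\sigma$ be the sum of $\sigma$ and its mirror image. In both cases,
\begin{equation}\label{eq:green}
G\sigma(x)=\int_NG_N(x,y)\,d\hat\sigma(y),\qquad G_N(x,y)=-\theta\log d(x,y)+R(x,y),\qquad\theta=\frac{2n}\Lambda,
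\end{equation}
with $R$ continuous on $N\times N$. Indeed, the Green operator of $N$ and the operator with kernel $-\theta\log d$, cut off near the diagonal, both have principal symbol $|\xi|^{-n}$. Their difference has order $-n-1$, hence a continuous kernel.

Balls $B_r(x)$ are open balls of $N$. For a signed measure $\sigma=f\,dV+f'\,ds$, where $ds$ is the length on $\Gamma$, a set $E\subset N$ and a scale $r>0$, we put
$$\|\sigma\|_{E,r}=\Big(r^n\int_E|f|^2dV+r\int_{E\cap\Gamma}|f'|^2ds\Big)^{1/2}.$$
By the Cauchy-Schwarz inequality, if $E\subset B_{2r}(x)$, then
\begin{equation}\label{eq:CS}
\int_E\Big(1+\log^+\frac r{d(z,y)}\Big)d|\sigma|(y)\leq C\|\sigma\|_{E,r}\qquad\text{for all }z\in N.
\end{equation}
For $B=B_r(x)$, let $w_B$ be the mean of $w$ over $B$ with respect to $dV$, and put
$$\tau_B=r^{-n}dV|_B+r^{-1}ds|_{\Gamma\cap B},\qquad\Omega_p(w,B)=\int\big(e^{p|w-w_B|}-1\big)d\tau_B .$$

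Given a sequence $u_k\in X$, we write $\mu_k=\mu[u_k]$ and define $w_k$ by
\begin{equation}\label{eq:rep}
u_k(x)=w_k(x)-\theta\int_N\log d(x,y)\,d\hat\mu_k(y).
\end{equation}
The blow-up analysis will use only the following two properties:
\begin{equation}\label{eq:W}
\sup_k\mu_k(M)<\infty,\qquad\lim_{r\to0}\ \limsup_{k\to\infty}\ \sup_{x\in N,\ s\leq r}\Omega_p(w_k,B_s(x))=0\quad\text{for every }p>0 .
\end{equation}

\begin{lem}\label{lem:W}
If $I'(u_k)\to0$, then $\mu_k(M)\to\rho$ and \eqref{eq:W} holds.
\end{lem}

\begin{proof}
The first claim follows by applying $I'(u_k)$ to the constant $1$. Applying $G$ to $I'(u_k)$ gives
\begin{equation}\label{eq:split}
u_k-\bar u_k=e_k-G\omega+G\mu_k .
\end{equation}
So $w_k=\bar u_k+w_k'+w_k''$, where $w_k'=e_k-G\omega$ and $w_k''=\int R(\cdot,y)\,d\hat\mu_k(y)$. The functions $w_k''$ are equicontinuous, so it is enough to consider $w_k'$.

Since $H^{n/2}\subset W^{1,n}$, the sequence $w_k'$ converges in $W^{1,n}(N)$. Hence $\|\nabla w_k'\|_{L^n(B)}\to0$ as the radius of $B$ tends to zero, uniformly in $k$ and in the center. Trudinger's inequality and its trace version give, after scaling,
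$$\int\exp\Big(\frac{c\,|w-w_B|}{\|\nabla w\|_{L^n(B)}}\Big)d\tau_B\leq C$$
on all small balls, with fixed $c,C>0$. Since $e^{ts}-1\leq t(e^s-1)$ for $0\leq t\leq1$, we get $\Omega_p(w,B)\leq Cp\|\nabla w\|_{L^n(B)}$ as soon as $p\|\nabla w\|_{L^n(B)}\leq c$. This proves \eqref{eq:W}.
\end{proof}

In the rest of this section we assume \eqref{eq:W}. Constants do not depend on $k$. If $B'\subset B$ are small balls and the radius of $B'$ is at least half that of $B$, then $|w_{B'}-w_B|\leq C\Omega_4(w,B)$. We can therefore fix a small $r_0>0$ and discard finitely many $k$, so that
$$\Omega_4(w_k,B)\leq1,\qquad|(w_k)_{B'}-(w_k)_B|\leq\tfrac14$$
for all such balls of radius at most $2r_0$. Iterating over dyadic radii, we obtain
\begin{equation}\label{eq:drift}
|(w_k)_{B_r(x)}-(w_k)_{B_s(x)}|\leq\frac12\log\frac rs+1,\qquad0<s\leq r\leq r_0 .
\end{equation}

For $x\in N$ and $0<r\leq r_0$, we define the \emph{height}
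$$H_k(x,r)=(w_k)_{B_r(x)}+n\log r-\theta\int_N\log\big(r+d(x,y)\big)\,d\hat\mu_k(y).$$
By \eqref{eq:rep}, for $z\in N$,
\begin{equation}\label{eq:local}
u_k(z)+n\log r=H_k(x,r)+\big(w_k(z)-(w_k)_{B_r(x)}\big)+V_k(z),
\end{equation}
where
$$V_k(z)=\theta\int_N\log\frac{r+d(x,y)}{d(z,y)}\,d\hat\mu_k(y).$$
Put $\e_0=1/(8\theta)$.

\begin{lem}\label{lem:H}
Let $L\geq1$, $x,x'\in N$ and $r,s\in(0,r_0]$.
\begin{itemize}
\item[(1)] If $d(x,x')\leq Lr$ and $r/L\leq s\leq Lr$, then $|H_k(x,r)-H_k(x',s)|\leq C(L)$.
\item[(2)] If $K>0$, or if $x\in\Gamma$, then $H_k(x,r)\leq C$.
\item[(3)] If $\hat\mu_k(B_{2r}(x))\leq\e_0$, then $\|\hat\mu_k\|_{B_r(x),r}\leq C\big(e^{H_k(x,r)}+e^{H_k(x,r)/2}\big)$.
\item[(4)] If $s\leq r$, then
$$H_k(x,r)\leq H_k(x,s)+\Big(n+\frac12-\theta\,\hat\mu_k(B_{Ls}(x))\Big)\log\frac rs+C(L).$$
\end{itemize}
\end{lem}

\begin{proof}
(1) The ratio of $r+d(x,y)$ and $s+d(x',y)$ is bounded above and below in terms of $L$. To compare the means of $w_k$, join $x$ to $x'$ by at most $L+1$ steps of length at most $r$. Two consecutive balls of radius $r$ lie in one ball of radius $2r$, so their means differ by at most $1/2$. Then use \eqref{eq:drift} at $x'$.

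(2) Write $B=B_r(x)$ and $H=H_k(x,r)$. For $z\in B$ we have $d(z,y)\leq r+d(x,y)$, so $V_k\geq0$ on $B$. If $K>0$, then \eqref{eq:local} and Jensen's inequality give $\hat\mu_k(B)\geq ce^H$. If $K\equiv0$ and $x\in\Gamma$, then $h>0$, and the mean of $|w_k-(w_k)_B|$ over $\Gamma\cap B$ is bounded. Jensen's inequality on $\Gamma\cap B$ gives $\hat\mu_k(B)\geq ce^{H/2}$. In both cases the mass bound implies $H\leq C$.

(3) We argue as in \cite{BM}. For $z\in B$ and $y\notin B_{2r}(x)$, the integrand of $V_k$ is at most $\log3$. So
$$V_k(z)\leq C+\theta\int_{B_{2r}(x)}\log\frac{3r}{d(z,y)}\,d\hat\mu_k(y),$$
and the last integrand is nonnegative. We may assume $\hat\mu_k(B_{2r}(x))>0$. Since $4\theta\e_0=1/2$, Jensen's inequality gives
$$e^{4V_k(z)}\leq\frac C{\hat\mu_k(B_{2r}(x))}\int_{B_{2r}(x)}\Big(\frac{3r}{d(z,y)}\Big)^{1/2}d\hat\mu_k(y).$$
Thus $\int e^{4V_k}d\tau_B\leq C$. Also $\int e^{4|w_k-(w_k)_B|}d\tau_B\leq C$. By \eqref{eq:local} and the Cauchy-Schwarz inequality,
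$$r^n\int_Be^{2u_k}dV\leq Ce^{2H},\qquad r\int_{\Gamma\cap B}e^{u_k}ds\leq Ce^H .$$

(4) The function $\log\frac{r+d(x,y)}{s+d(x,y)}$ is nonnegative on $N$, and it is at least $\log\frac rs-\log(1+L)$ on $B_{Ls}(x)$. Since $\hat\mu_k\geq0$, the claim follows from \eqref{eq:drift}.
\end{proof}

Next we recall the classification of entire solutions. Consider a continuous function $U$ on $\R^n$ and a finite measure $\mu$ such that
\begin{equation}\label{eq:entire}
U(z)=\theta\int_{\R^n}\log\frac{1+|y|}{|z-y|}\,d\mu(y)+\text{const}.
\end{equation}
\begin{itemize}
\item[(E1)] If $\mu=K_0e^Udz$ with a constant $K_0>0$, then $\mu(\R^n)=\Lambda$ and
$$K_0e^{U(z)}=n!\Big(\frac{2\lambda}{\lambda^2+|z-z_0|^2}\Big)^n$$
for some $\lambda>0$ and $z_0\in\R^n$. See \cite{CLi} for $n=2$, \cite{Lin} for $n=4$ and \cite{WX,Mar1} for all even $n$.

\item[(E2)] Let $n=2$, let $U$ be even in $z^2$, and let $\mu=K_0e^Udz+2h_0e^{U/2}ds|_{\{z^2=0\}}$, with constants $K_0,h_0\geq0$ not both zero. Then $\mu(\R^2)=8\pi$ and
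$$e^{U(z)}=\frac{8\lambda^2}{\big[K_0\lambda^2+(z^1-t)^2+(|z^2|+h_0\lambda/\sqrt2)^2\big]^2}$$
for some $\lambda>0$ and $t\in\R$. We put $z_0=(t,0)$. Here $U$ solves $-\Delta U=K_0e^U$, $\partial_\nu U=h_0e^{U/2}$ in the upper half plane, and for $K_0>0$ the result is in \cite{LZ} (or \cite{CLi}, if $h_0=0$). For $K_0=0$, the trace of $U/2$ solves $(-\Delta)^{1/2}v=\frac12h_0e^v$ on $\R$, and the result is in \cite{DMR}.
\end{itemize}
Conversely, all these functions satisfy \eqref{eq:entire}.

Define the concentration radius
$$r_k(x)=\sup\{r\leq r_0:\ \hat\mu_k(B_r(x))\leq\e_0\}.$$
It is positive, even and $1$-Lipschitz, and $\hat\mu_k(B_{r_k(x)}(x))\leq\e_0$. We call $x_k\in M$ a \emph{concentration sequence} if $s_k:=r_k(x_k)\to0$ and, for each $L$,
\begin{equation}\label{eq:conc}
r_k\geq s_k/2\quad\text{on }B_{Ls_k}(x_k)\qquad\text{for large }k.
\end{equation}
By evenness, it is enough to check \eqref{eq:conc} at points of $M$.

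\begin{lem}\label{lem:profile}
Let $x_k$ be a concentration sequence. After passing to a subsequence, $H_k(x_k,s_k)$ is bounded and
\begin{equation}\label{eq:full}
\lim_{L\to\infty}\lim_{k\to\infty}\hat\mu_k(B_{Ls_k}(x_k))=\Lambda .
\end{equation}
Moreover, there are $a_k\in M$ with $d(a_k,x_k)\leq Cs_k$, a fixed multiple $\lambda_k$ of $s_k$, and a number $m$, such that
\begin{equation}\label{eq:core}
\|\mu_k-m\beta_{a_k,\lambda_k}\|_{B_{Ls_k}(x_k),s_k}\to0\qquad\text{for every }L.
\end{equation}
Either $a_k\in\partial M$ and $m=4\pi$, or $d(a_k,\partial M)/\lambda_k\to\infty$ and $m=\Lambda$.
\end{lem}

\begin{proof}
Along a subsequence, one of two cases occurs.

Case 1: $\Gamma=\emptyset$, or $d(x_k,\Gamma)/s_k\to\infty$. We put $o_k=x_k$. Since $\hat\mu_k(B_{2s_k}(x_k))>\e_0$, we must have $K>0$.

Case 2: $d(x_k,\Gamma)/s_k$ has a finite limit. We let $o_k$ be the point of $\Gamma$ nearest to $x_k$.

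We use the coordinates $z\mapsto\exp_{o_k}(s_kz)$. In Case 2 we choose them so that $M$ corresponds to $\{z^2\geq0\}$. Let $H_k=H_k(o_k,s_k)$, and assume $o_k\to o$. By Lemma \ref{lem:H}(2), $H_k\leq C$. Cover $B_{Ls_k}(o_k)$ by $C(L)$ balls of radius $s_k/4$. By \eqref{eq:conc} and Lemma \ref{lem:H}(1),(3),
\begin{equation}\label{eq:L2}
\|\hat\mu_k\|_{B_{Ls_k}(o_k),s_k}\leq C(L)\big(e^{H_k}+e^{H_k/2}\big).
\end{equation}
Since $\hat\mu_k(B_{2s_k}(x_k))>\e_0$, this shows that $H_k$ is also bounded from below. Hence $H_k(x_k,s_k)$ is bounded. We may assume that $H_k\to H$, and that the densities of the rescaled measures converge weakly in $L^2_{loc}$ to those of a finite measure $\mu$ on $\R^n$.

Consider \eqref{eq:local} with $x=o_k$ and $r=s_k$, and let $z$ stay in a compact set of $\R^n$. The part of $V_k$ coming from $d(o_k,y)\geq Ls_k$ is $O(1/L)$. The remaining part converges uniformly in $z$, because the functions $\log|z-\cdot|$ form a compact family in $L^2$ of a ball and in $L^2$ of a segment. Therefore
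$$H_k+V_k\to U:=H+\theta\int\log\frac{1+|y|}{|\cdot-y|}\,d\mu(y)\qquad\text{locally uniformly.}$$
By \eqref{eq:W}, $\Omega_2(w_k,B_{Ls_k}(o_k))\to0$ for each $L$. In particular, the means of $w_k$ over $B_{Ls_k}(o_k)$ and $B_{s_k}(o_k)$ differ by $o(1)$. So $\exp(w_k-(w_k)_{B_{s_k}(o_k)})\to1$ in $L^2_{loc}(\R^n)$, and in Case 2 also in $L^2_{loc}$ of the line.

It follows that the rescaled densities converge strongly in $L^2_{loc}$. The limit is $\mu=K(o)e^Udz$ in Case 1, and $\mu=K(o)e^Udz+2h(o)e^{U/2}ds$ with $U$ even in Case 2. Now (E1) or (E2) applies. This gives \eqref{eq:full}, and \eqref{eq:core} with $a_k=\exp_{o_k}(s_kz_0)$ and $\lambda_k=\lambda s_k$. In Case 2, $\mu_k$ carries half of the mass of $\hat\mu_k$ on each ball centered at $o_k$, so $m=4\pi$.
\end{proof}

\begin{lem}\label{lem:select}
Suppose $\min r_k\to0$. After passing to a subsequence, there are concentration sequences $x_k^1,\dots,x_k^l$ as in Lemma \ref{lem:profile}, with scales $s_k^i=r_k(x_k^i)$, and a constant $c_0\in(0,1]$, such that
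\begin{equation}\label{eq:sep}
\frac{d(x_k^i,x_k^j)}{s_k^i+s_k^j}\to\infty\qquad(i\neq j)
\end{equation}
and
\begin{equation}\label{eq:whitney}
r_k(x)\geq c_0\min_id(x,x_k^i)\qquad\text{for all }x\in M.
\end{equation}
\end{lem}

\begin{proof}
Let $x_k^1\in M$ be a minimum point of $r_k$. This is a concentration sequence. Suppose that $x_k^1,\dots,x_k^l$ have been chosen and satisfy \eqref{eq:sep}, and let $\delta_k(x)=\min_id(x,x_k^i)$. If $\max_M\delta_k/r_k$ is bounded, we stop.

Otherwise, let $y_k\in M$ be a maximum point of $\delta_k/r_k$ and $t_k=r_k(y_k)$. Along a subsequence, $\delta_k(y_k)/t_k\to\infty$, and so $t_k\to0$. On $M\cap B_{Lt_k}(y_k)$ we have $\delta_k\geq\delta_k(y_k)/2$ for large $k$, hence $r_k\geq t_k/2$ by maximality. Thus $y_k$ is a concentration sequence, and $d(y_k,x_k^i)/t_k\to\infty$. We also have $d(y_k,x_k^i)/s_k^i\to\infty$. If not, \eqref{eq:conc} for $x_k^i$ would give $t_k\geq s_k^i/2\geq c\,\delta_k(y_k)$ along a subsequence. So we can add $x_k^{l+1}=y_k$.

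By \eqref{eq:full} and \eqref{eq:sep}, $l\Lambda\leq\sup_k\hat\mu_k(N)$. Hence the process stops.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:1}

In this section, we show that the mass decays geometrically away from the bubbles, and that such a decay implies the $C^0$-convergence. We use the dyadic sets
$$A^0(x,s)=B_{2s}(x),\qquad A^j(x,s)=B_{2^{j+1}s}(x)\setminus B_{2^js}(x)\quad(j\geq1).$$
In the situation of Lemma \ref{lem:select}, divide $M$ into disjoint Borel sets $M_k^1,\dots,M_k^l$ such that $x_k^i$ is a nearest one among the points $x_k^1,\dots,x_k^l$ for every $x\in M_k^i$. Let $\mu_k^i$ be the restriction of $\mu_k$ to $M_k^i$.

\begin{lem}\label{lem:decay}
For all $i$, all $j\geq0$ and all large $k$,
$$\|\mu_k^i\|_{A^j(x_k^i,s_k^i),\,2^js_k^i}\leq C\,2^{-j/2}.$$
\end{lem}

\begin{proof}
Write $x_k=x_k^i$ and $s_k=s_k^i$. The case $j=0$ follows from \eqref{eq:core}. Since $\theta\Lambda=2n$, by \eqref{eq:full} we can fix $L$ such that $\theta\hat\mu_k(B_{Ls_k}(x_k))\geq2n-\frac12$ for large $k$. The coefficient of $\log\frac rs$ in Lemma \ref{lem:H}(4) is then at most $1-n\leq-1$. Therefore
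\begin{equation}\label{eq:fast}
H_k(x_k,r)\leq C-\log\frac r{s_k},\qquad\tfrac12c_0s_k\leq r\leq r_0,
\end{equation}
where for $r<s_k$ we used Lemma \ref{lem:H}(1).

Let $j\geq1$, $r=2^js_k$ and $E=M_k^i\cap A^j(x_k,s_k)$. For $x\in E$, \eqref{eq:whitney} gives $c_0r\leq r_k(x)\leq r_0$. So $\hat\mu_k(B_{c_0r}(x))\leq\e_0$. By Lemma \ref{lem:H}(1) and \eqref{eq:fast},
$$H_k(x,\tfrac12c_0r)\leq H_k(x_k,\tfrac12c_0r)+C\leq C-j\log2 .$$
Lemma \ref{lem:H}(3) now gives $\|\hat\mu_k\|_{B_{c_0r/2}(x),r}\leq C2^{-j/2}$. The set $E$ is covered by a bounded number of such balls, and $\mu_k^i\leq\hat\mu_k$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:C0}
Let $x_k\in M$ and $s_k\to0$. Let $\sigma_k=f_k\,dV+f_k'\,ds$ be signed measures on $M$ with $\sigma_k(M)=0$. Suppose that the numbers $b_{k,j}=\|\sigma_k\|_{A^j(x_k,s_k),2^js_k}$ satisfy
$$b_{k,j}\leq C2^{-j/2},\qquad\lim_{k\to\infty}b_{k,j}=0\quad\text{for each }j.$$
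Then $\sigma_k\to0$ in total variation and in $X^*$, and $G\sigma_k\to0$ in $C^0(M)$ and in $X$.
\end{lem}

\begin{proof}
By \eqref{eq:CS} and dominated convergence, $|\sigma_k|(M)\leq C\sum_jb_{k,j}\to0$. For $z\in N$, put
$$\ell_z(y)=\log\frac{d(z,y)}{s_k+d(z,x_k)} .$$
Let $r=2^js_k$ and $y\in A^j(x_k,s_k)$. The fraction is at most $2^{j+1}$. It is at least $1/4$ if $d(z,x_k)\geq4r$, and at least $d(z,y)/(5r)$ otherwise. Hence
\begin{equation}\label{eq:kernel}
|\ell_z(y)|\leq C(1+j)+\log^+\frac r{d(z,y)} .
\end{equation}
Using $\sigma_k(M)=0$ and \eqref{eq:CS}, we get
$$\sup_{z\in N}\Big|\int\log d(z,y)\,d\sigma_k(y)\Big|=\sup_{z\in N}\Big|\int\ell_z\,d\sigma_k\Big|\leq C\sum_j(1+j)\,b_{k,j}\to0 .$$
The same then holds for $\hat\sigma_k$, and \eqref{eq:green} shows that $v_k=G\sigma_k\to0$ uniformly. By G\aa rding's inequality,
$$\|v_k\|_X^2\leq C\big(\langle Pv_k,v_k\rangle+\|v_k\|_{L^2}^2\big)=C\Big(\int v_k\,d\sigma_k+\|v_k\|_{L^2}^2\Big)\to0$$
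when $P\geq0$. For general $P$ the same estimate holds with a larger constant in front of $\|v_k\|_{L^2}^2$. Finally, $\sigma_k=Pv_k\to0$ in $X^*$.
\end{proof}

\begin{prop}\label{prop:main}
Assume \eqref{eq:W}. After passing to a subsequence, either the densities of $\mu_k$ are bounded in $L^2(M)$ and $L^2(\partial M)$, or there are $a_k^i,\lambda_k^i,m_k^i$ satisfying (1) and (2) of Theorem \ref{thm:1}, such that $\sigma_k=\mu_k-\sum_im_k^i\beta_k^i$ satisfies
$$|\sigma_k|(M)+\|G\sigma_k\|_{C^0(M)}+\|G\sigma_k\|_X\to0 .$$
\end{prop}

\begin{proof}
Suppose first that $r_k\geq2r$ on $N$ for a fixed $r>0$, along a subsequence. By Lemma \ref{lem:H}(1),(2), $H_k(\cdot,r)\leq C$ on $N$. Lemma \ref{lem:H}(3) gives the first alternative.

Otherwise $\min r_k\to0$. Take $x_k^i,s_k^i$ from Lemma \ref{lem:select}, and $a_k^i,\lambda_k^i,m^i$ from Lemma \ref{lem:profile}. Then (1) follows from \eqref{eq:sep}. Define $m_k^i=\mu_k^i(M)$. By \eqref{eq:sep}, for fixed $j$ and large $k$ we have $M\cap A^j(x_k^i,s_k^i)\subset M_k^i$. So \eqref{eq:core} gives
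$$\|\mu_k^i-m^i\beta_k^i\|_{A^j(x_k^i,s_k^i),2^js_k^i}\to0\qquad\text{for each }j.$$
Since $D_{a,\lambda}\geq c(\lambda^2+d(\cdot,a)^2)$, the measure $\beta_k^i$ also satisfies the bound of Lemma \ref{lem:decay}. Summing over $j$, we find $m_k^i\to m^i$, which is (2). Thus each of the measures $\mu_k^i-m_k^i\beta_k^i$ satisfies the assumptions of Lemma \ref{lem:C0}. Their sum is $\sigma_k$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:1}}]
By Lemma \ref{lem:W}, Proposition \ref{prop:main} applies. In the first alternative, $\mu_k$ is precompact in $X^*$, because the maps $X\to L^2(M)$ and $X\to L^2(\partial M)$ are compact. By \eqref{eq:split}, $u_k-\bar u_k$ converges in $X$ along a subsequence. By Trudinger's inequality, the two integrals in
$$\mu_k(M)=e^{\bar u_k}\int_MKe^{u_k-\bar u_k}dV+e^{\bar u_k/2}\int_{\partial M}he^{(u_k-\bar u_k)/2}ds$$
converge to nonnegative limits, not both zero. Since $\mu_k(M)\to\rho\in(0,\infty)$, the sequence $\bar u_k$ is bounded. So a subsequence of $u_k$ converges in $X$.

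In the second alternative we have (1)--(3). By \eqref{eq:split}, $\mathcal R_k-e_k=G\sigma_k$, which gives (4).
\end{proof}

\begin{rem}
In case (A), Proposition \ref{prop:main} also applies to exact solutions with rough potentials. Let $Pu_k+\varphi=e^{\kappa_k+u_k}$, where the smooth functions $\kappa_k$ converge in $BMO$. By the John-Nirenberg inequality, the sequence $u_k+\kappa_k$ satisfies \eqref{eq:W} with $K=1$. So on a closed manifold the quantization of Li-Shafrir remains true when the logarithms of the potentials converge only in $BMO$.
\end{rem}

\section{Proof of Theorem \ref{thm:2}}\label{sec:2}

Part (1) follows at once from Theorem \ref{thm:1}(2),(3). In this section, we construct the sequences for part (2). Write $m=m_*$ and $\rho=lm$. In case (B), all the centers will lie on $\partial M$. We put $\Phi_{a,\lambda}=mG\beta_{a,\lambda}$, and we let $D_a(z)$ be the limit of $\lambda^{-2}D_{a,\lambda}(\exp_a(\lambda z))$ as $\lambda\to0$. The entire solution in (E1) or (E2) with the curvatures at $a$, center $0$ and scale $1$ has the form
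$$U_a=\kappa(a)-n\log D_a,$$
where $\kappa$ is a bounded function of $a$.

\begin{lem}\label{lem:Phi}
As $\lambda\to0$, we have $\Phi_{a,\lambda}+n\log D_{a,\lambda}\to\Lambda R(\cdot,a)$ uniformly on $M$.
\end{lem}

\begin{proof}
The measure $\tilde\beta=\frac m\Lambda\hat\beta_{a,\lambda}$ is a probability measure on $N$ which converges weakly to the Dirac mass at $a$. By \eqref{eq:green}, it is enough to show that
$$2\int\log d(x,y)\,d\tilde\beta(y)-\log D_{a,\lambda}(x)\to0$$
along any sequence of points $x\in M$ and scales $\lambda\to0$. Subtract $2\log(\lambda+d(x,a))$ from both terms. By \eqref{eq:kernel} and \eqref{eq:CS}, the sets $A^j(a,\lambda)$ with large $j$ then contribute uniformly little to the integral. If $d(x,a)/\lambda\to\infty$, both terms tend to zero. If $x=\exp_a(\lambda z)$ and $z$ converges, the difference tends to
$$2\int_{\R^n}\log|z-y|\,d\beta_0(y)-\log D_a(z),$$
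where $\beta_0$ is the limit of the rescaled measures $\tilde\beta$. This expression is constant in $z$, because $U_a$ satisfies \eqref{eq:entire}. Letting $|z|\to\infty$, we see that it vanishes.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:2}(2)}]
Fix distinct centers $a^1,\dots,a^l$ and $t\geq0$. We let a parameter $T$ tend to $+\infty$. If $l=1$, we take $t=0$ and $\e^1=0$. If $l\geq2$, we put
$$\e^1=-\e^2=t/\sqrt T,\qquad\e^i=0\quad(i\geq3).$$
Define $b^i$ and $T^i$ by
$$b^i=\Lambda R(a^i,a^i)-G\omega(a^i)+\Lambda\sum_{j\neq i}G_N(a^i,a^j),\qquad n(1+2\e^i)T^i=nT+\kappa(a^i)-b^i .$$
Let $\lambda^i=e^{-T^i}$, $\beta^i=\beta_{a^i,\lambda^i}$, $\Phi^i=\Phi_{a^i,\lambda^i}$, and
$$\beta=\sum_im(1+\e^i)\beta^i,\qquad v=-nT+G(\beta-\omega)=-nT-G\omega+\sum_i(1+\e^i)\Phi^i .$$
Since $\beta(M)=\rho$, we have $Pv+\omega=\beta$.

\emph{The derivative.} Divide $M$ into fixed sets $M^i$ according to the nearest center. Lemma \ref{lem:Phi} and the choice of $T^i$ give
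$$v(\exp_{a^i}(\lambda^iz))+n\log\lambda^i=n(1+2\e^i)T^i-nT+b^i-n\log D_{a^i}(z)+o(1)\to U_{a^i}(z)$$
locally uniformly. They also give
$$v\leq C-n\log\lambda^i-2n(1+\e^i)\log\Big(1+\frac{d(\cdot,a^i)}{\lambda^i}\Big)\qquad\text{on }M^i .$$
So the restriction of $\mu[v]$ to $M^i$ satisfies the bound of Lemma \ref{lem:decay} around $a^i$ at scale $\lambda^i$, and $\mu[v](M^i)\to m$.

Fix smooth functions $0\leq\eta^i\leq1$, supported in $M^i$ and equal to $1$ near $a^i$. For fixed $\gamma\in\R$, the mass $\mu[v+\gamma\eta^i](M^i)$ tends to $m'e^\gamma+m''e^{\gamma/2}$, where $m',m''\geq0$ and $m'+m''=m$. This limit is strictly increasing in $\gamma$. By the intermediate value theorem, there are $\gamma^i\to0$ such that
$$u=v+\sum_i\gamma^i\eta^i\qquad\text{satisfies}\qquad\mu[u](M^i)=m(1+\e^i)\quad\text{for all }i.$$
Lemma \ref{lem:C0} applies to $\sigma^i=\mu[u]|_{M^i}-m(1+\e^i)\beta^i$. Hence
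$$I'(u)=\sum_i\gamma^iP\eta^i-\sum_i\sigma^i\to0\qquad\text{in }X^* .$$
Since $\mu[u]$ concentrates at the points $a^i$, no subsequence of these functions converges in $X$ or in $X/\R$.

\emph{The level.} We have $I(u)-I(v)\to0$, because $\gamma^i\to0$ and the measures $\beta$ and $\mu[v]$ have bounded mass. The two exponential integrals in $I(v)$ have limits in $[0,\rho]$ which do not depend on $t$. The other terms are
$$\frac12\langle Pv,v\rangle+\int v\,d\omega=\frac12\int G\beta\,d\beta-\frac12\int G\omega\,d\omega-n\rho T .$$
By Lemma \ref{lem:Phi},
$$\int\Phi^j\,d\beta^i\to\Lambda G_N(a^i,a^j)\quad(i\neq j),\qquad\int\Phi^i\,d\beta^i=2nT^i+c_1(a^i)+o(1),$$
where $c_1$ is a bounded function. Moreover, since $(1+\e)^2/(1+2\e)=1+\e^2/(1+2\e)$,
$$\sum_im(1+\e^i)^2nT^i=n\rho T+2mnt^2+m\sum_i\big(\kappa(a^i)-b^i\big)+o(1).$$
Adding up, we obtain
$$I(u)\to2mnt^2-\frac{m\Lambda}2\sum_{i\neq j}G_N(a^i,a^j)+c_2(a^1,\dots,a^l),$$
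where $c_2$ is bounded and does not depend on $t$. The limit is finite, which settles the case $l=1$.

Let $l\geq2$ and $c\in\R$. Since $G_N$ is bounded from below and tends to $+\infty$ on the diagonal, we can choose $a^1$ so close to $a^2$ that the limit for $t=0$ is less than $c$. A suitable $t>0$ then makes the limit equal to $c$.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:3}

In this section, $M$ is a closed surface and $\mathcal J'(v^k)\to0$. Since $\mathcal J$ is of class $C^1$, we may assume by approximation that each $v^k$ is smooth. Put
$$f_j^k=\rho_j\frac{h_je^{(Av^k)_j}}{\int_Mh_je^{(Av^k)_j}dV},\qquad z^k=Gf^k,\qquad e^k=v^k-z^k .$$
For $\xi$ with mean zero, $\mathcal J'(v^k)\xi=\sum_jd_j\int_M\nabla e_j^k\cdot\nabla(A\xi)_j\,dV$. Since $A$ is invertible, $e^k\to0$ in $H^1$. Passing to a subsequence, $f^kdV$ converges weakly to a vector of measures $\mu=(\mu_1,\dots,\mu_q)$. We set $\gamma_p=0$ for $p\notin S$.

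We need some standard facts on compact Lie groups \cite{BtD}. There is a compact simply connected group $\mathcal K$ of unitary matrices whose complexified Lie algebra has Chevalley generators $\sH_j=\sH_j^*$, $\sE_j$, $\sE_j^*$ with
$$[\sH_i,\sH_j]=0,\qquad[\sH_j,\sE_i]=a_{ij}\sE_i,\qquad[\sE_i,\sE_j^*]=\delta_{ij}\sH_i .$$
Write $\xi\cdot\sH=\sum_j\xi_j\sH_j$. Two elements of the maximal torus are conjugate in $\mathcal K$ if and only if they are conjugate under the Weyl group. Since $\mathcal K$ is simply connected, $\exp(2\pi i\,\xi\cdot\sH)$ is the identity if and only if $\xi\in\Z^q$. Hence, for $\xi,\xi'\in\R^q$,
\begin{equation}\label{eq:conj}
\exp(-2\pi i\,\xi'\cdot\sH)\text{ is conjugate to }\exp(-2\pi i\,\xi\cdot\sH)\quad\Longleftrightarrow\quad\xi'\in W\xi+\Z^q .
\end{equation}

\begin{lem}\label{lem:hol}
For every $p\in M$, the vector $\sigma=\mu(\{p\})/4\pi$ belongs to $\gamma_p-W\gamma_p+\Z^q$.
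\end{lem}

\begin{proof}
Take a complex isothermal coordinate $x$ centered at $p$, with $g=e^\chi|dx|^2$ on a neighborhood of the closed unit disk, which contains no other point of $S$. In this proof, $B_r$, $\nabla$ and $\Delta$ are Euclidean. Put $\gamma=\gamma_p$ and
$$F=e^\chi f^k,\qquad\Psi=z^k+2\gamma\log|x|,\qquad g_j=\log F_j-(A\Psi)_j .$$
The function $g_j$ is the sum of $(Ae^k)_j$, a constant and a fixed smooth function. So on $B_1\setminus\{0\}$,
\begin{equation}\label{eq:err}
|\Delta\Psi+F|\leq C,\qquad|\nabla g_j|\leq C(1+|\nabla e^k|).
\end{equation}
Green's formula gives, on $B_{1/2}\setminus\{0\}$,
\begin{equation}\label{eq:grad}
\nabla z^k(x)=-\frac1{2\pi}\int_{B_1}\frac{x-y}{|x-y|^2}F(y)\,dy+O(1).
\end{equation}

\emph{Step 1: the curvature.} On $B_1\setminus\{0\}$, consider the smooth $\mathcal K$-connection $d+\mathcal A$, where
$$\mathcal A=\Theta\,dx-\Theta^*d\bar x,\qquad\Theta=\frac12\,\partial\Psi\cdot\sH+\frac12\sum_j\sqrt{F_j}\,\sE_j .$$
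Its curvature is $\mathcal F=-(\partial\Theta^*+\bar\partial\Theta+[\Theta,\Theta^*])\,dx\wedge d\bar x$. The commutation relations give
$$\mathcal F=-\frac14\Big((\Delta\Psi+F)\cdot\sH+\sum_j\sqrt{F_j}\,\big(\bar\partial g_j\,\sE_j+\partial g_j\,\sE_j^*\big)\Big)dx\wedge d\bar x .$$
The functions $\sqrt{F_j}$ are bounded in $L^2$. By \eqref{eq:err} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:curv}
\int_{B_r}|\mathcal F|\leq C\big(r+\|\nabla e^k\|_{L^2}\big).
\end{equation}

\emph{Step 2: the holonomy.} In polar coordinates $(r,\vartheta)$, let $Y_k(r)\in\mathcal K$ be the value at $\vartheta=2\pi$ of the solution of $Y'=-\mathcal A(\partial_\vartheta)Y$, $Y(0)=\mathrm{Id}$. For two equations of this form with anti-Hermitian coefficients, the solutions differ by at most the $L^1$ distance of the coefficients. Since
$$\mathcal A(\partial_\vartheta)=\frac i2\,r\partial_r\Psi\cdot\sH+O(r|F|^{1/2}),$$
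we get, for every $\xi\in\R^q$,
\begin{equation}\label{eq:abel}
\big|Y_k(r)-\exp\big(-2\pi i(\gamma-\xi)\cdot\sH\big)\big|\leq C\int_{\partial B_r}\Big(\Big|\partial_rz^k+\frac{2\xi}r\Big|+|F|^{1/2}\Big)ds .
\end{equation}

Fix $k$. We have $|F|\leq C_k|x|^{2\delta-2}$ for some $\delta\in(0,\frac12)$, and so $|\nabla z^k|\leq C_k|x|^{2\delta-1}$ by \eqref{eq:grad}. Taking $\xi=0$ in \eqref{eq:abel}, we see that $Y_k(r')\to\exp(-2\pi i\gamma\cdot\sH)$ as $r'\to0$. Let $\mathcal C$ be the conjugacy class of this limit.

On the annulus $r'\leq|x|\leq r$, pass to a gauge in which $\mathcal A(\partial_r)=0$. This replaces the holonomies by conjugates, and in this gauge $\partial_r\mathcal A(\partial_\vartheta)=\mathcal F(\partial_r,\partial_\vartheta)$. So $Y_k(r)$ differs from a conjugate of $Y_k(r')$ by at most $C\int_{B_r}|\mathcal F|$. Letting $r'\to0$ and using \eqref{eq:curv}, we obtain
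\begin{equation}\label{eq:class}
\operatorname{dist}(Y_k(r),\mathcal C)\leq C\big(r+\|\nabla e^k\|_{L^2}\big).
\end{equation}

\emph{Step 3: a good circle.} Choose $R_k\to0$ so slowly that the integrals of $F$ over $B_{R_k^2}$ and over $B_{\sqrt{R_k}}$ both tend to $4\pi\sigma$. Let $\mathcal N_k=B_{2R_k}\setminus B_{R_k}$, and consider \eqref{eq:grad} for $x\in\mathcal N_k$. The region $|y|<R_k^2$ contributes $-2\sigma x/|x|^2+o(1/R_k)$. The region $|y|>\sqrt{R_k}$ contributes $O(R_k^{-1/2})$. The region between them has mass $o(1)$, so its contribution is $o(R_k)$ in $L^1(\mathcal N_k)$. For the same reason, $\int_{\mathcal N_k}|F|^{1/2}=o(R_k)$. Thus
$$\int_{\mathcal N_k}\Big(\Big|\partial_rz^k+\frac{2\sigma}r\Big|+|F|^{1/2}\Big)=o(R_k).$$
So there are radii $t_k\in(R_k,2R_k)$ for which the right side of \eqref{eq:abel}, with $r=t_k$ and $\xi=\sigma$, tends to zero. Then $Y_k(t_k)\to\exp(-2\pi i(\gamma-\sigma)\cdot\sH)$. By \eqref{eq:class}, this limit lies in the compact set $\mathcal C$. The lemma follows from \eqref{eq:conj}.
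\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:3}}]
By Lemma \ref{lem:hol}, the atoms of $\mu$ outside $S$ have masses in $4\pi\Z^q$. So the set $\mathcal S$, consisting of $S$ and the atoms of $\mu$, is finite. Fix $s>1$ such that all $h_j$ belong to $L^s$, and let $s'$ be the conjugate exponent.

Near a point outside $\mathcal S$, the mass of $f^k$ is as small as we wish for large $k$. Jensen's inequality, as in Lemma \ref{lem:H}(3), shows that $e^{2s'|Az^k|}$ is bounded in $L^1$ of a neighborhood of the point. By Trudinger's inequality, $e^{2s'|Ae^k|}$ is bounded in $L^1(M)$. By H\"older's inequality, $h_je^{(Av^k)_j}$ is therefore bounded in $L^1_{loc}(M\setminus\mathcal S)$.

Suppose that $\int_Mh_je^{(Av^k)_j}dV\to\infty$ for some $j$, along a subsequence. Then $f_j^k\to0$ in $L^1_{loc}(M\setminus\mathcal S)$. Lemma \ref{lem:hol} gives
$$\rho_j=\sum_{p\in\mathcal S}\mu_j(\{p\})\in\Sigma_j,$$
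contrary to the assumption. So all these integrals are bounded from above. Since $\mathcal J(v^k)\leq C$ and $(d_ia_{ij})$ is positive definite, $v^k$ is bounded in $H^1$.

Pass to a weakly convergent subsequence. By Trudinger's inequality, $e^{(Av^k)_j}$ converges in every $L^b$ with $b<\infty$, so $f^k$ converges in $L^b$ for some $b>1$. Then $z^k=Gf^k$ converges in $H^1$, and so does $v^k=z^k+e^k$.
\end{proof}

\end{document}
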